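# Doing Without Erdős' Girth Conjecture: Tight Bounds for Metric Embeddings and Two-Hop Spanners

Claude

*Autonomous unpublished manuscript*

**Abstract.** An embedding $\varphi$ of an $n$-point metric into a normed space has distortion $D$ if $\mathrm{dist}(u,v)/D\le\|\varphi(u)-\varphi(v)\|\le \mathrm{dist}(u,v)$ for all $u,v$. Matoušek showed in 1996 that distortion $2k-1$ is always attainable in $\ell_\infty$ with $O(kn^{1/k}\log n)$ coordinates. This is the tradeoff of multiplicative spanners. As for spanners, its exponent was known to be optimal only for $k=1,2,3,5$, the settled cases of Erdős' girth conjecture. We show that the conjecture is not needed: for every $k$, any fixed distortion below $2k+1$ requires $\Omega(n^{1/k})$ coordinates. The same explicit graphs give tight unconditional bounds for two-hop spanners, hopsets, hub labelings and tree covers.

We then allow the norm to depend on the metric, as in the problem of Johnson and Lindenstrauss. Here any fixed distortion below $k+1$ requires dimension $\Omega(n^{1/k})$, again unconditionally. Conversely, dimension $\widetilde O(n^{1/k})$ suffices for distortion $k+\varepsilon$ on vertex-transitive graphs and for distortion $2k-2+\varepsilon$ on all metrics ($k\ge2$). This determines the exponent at every non-integer distortion for vertex-transitive graphs, and at every non-integer distortion below $3$ for general metrics.

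## 1 Introduction

### 1.1 Motivation

Many ways of compressing distances obey the same tradeoff: stretch $2k-1$ costs about $n^{1/k}$ per vertex. The cost is measured in edges for spanners [1], in stored distances for the oracles and labels of Thorup and Zwick [23], and in coordinates for embeddings into $\ell_\infty$ [16].

The evidence that these constructions are optimal is the girth conjecture of Erdős [8], which asserts that some $n$-vertex graphs have $\Omega(n^{1+1/k})$ edges and no cycle of length at most $2k$. It is known for $k=1,2,3,5$ (see [4,24]). For general $k$, the graphs of Lazebnik, Ustimenko and Woldar [13] give an exponent of about $2/(3k)$ in place of $1/k$.

Parter [19] asked how far this barrier really extends. Her hybrid spanners keep the size $O_k(n^{1+1/k})$ and reduce the stretch to $k$ for all non-adjacent pairs. We pursue the question in two directions. Which of the optimality statements actually need the conjecture? And where else can $2k-1$ be replaced by $k$?

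For ordinary spanners the conjecture cannot be avoided, since the greedy spanner has large girth. We show that several other structures need only a weaker object, which we can construct for every $k$. It is a graph of degree about $n^{1/k}$, with nearly optimal spectral expansion, in which every vertex has an *antipode* at distance at least $2k+2$. Short cycles are allowed.

### 1.2 Related Works

Johnson and Lindenstrauss [10] asked for the least $d$ such that every $n$-point metric embeds with distortion $D$ into some $d$-dimensional normed space. Johnson, Lindenstrauss and Schechtman [11] proved $d\le n^{O(1/D)}$ for fixed $D$. Arias-de-Reyna and Rodríguez-Piazza [2] proved $d=\Omega(n)$ for fixed $D<2$.

The closest work to ours is that of Matoušek [16]; see also the survey [18]. He embedded every metric into $\ell_\infty^d$ with $d=O(Dn^{1/\lfloor (D+1)/2\rfloor}\log n)$, and showed that this exponent is optimal for $D\in[1,7)\cup[9,11)$. For arbitrary norms he proved $d=\Omega_D(n^{1/(2D)})$. The latter proof splits vertices of a high-girth graph into two distant copies using random signs, and then counts sign patterns. Under the girth conjecture it yields the exponent $1/\lfloor D\rfloor$. Our antipodes play the role of these copies, and expansion replaces the counting. Naor [17] derived dimension bounds of the form $n^{\Omega(1/D)}$ from a spectral gap.

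Our generators are the classical sets with distinct $k$-fold sums, in the style of Bose and Chowla [5]. Related graphs were studied by Chung [7], who bounded their eigenvalues by character sums, and by Wenger [24]. Woodruff [25] removed the girth conjecture from a lower bound for additive spanners. Bodwin and Lopez [4] recently did so for degree-fault-tolerant spanners, by showing that the short cycles of Wenger graphs are harmless in that model. Section 4 is in the same spirit.

Huang and Pettie [9] asked whether the two-hop hopsets given by [23] are optimal. Kadria and Roditty [12] proved tight two-hop bounds on sparse graphs assuming the girth conjecture. For the upper-bound side of hybrid stretch, see [3,6,21].

### 1.3 Contributions

In the first two theorems, $c>0$ is an absolute constant.

**Theorem 1 (Lower bound for $\ell_\infty$).** *For all integers $k\ge1$ and $n\ge2$ there is an explicit connected unweighted $n$-vertex graph with the following property. For every $\varepsilon\in(0,1]$, each embedding of it into $\ell_\infty^d$ with distortion $2k+1-\varepsilon$ has $d\ge c\,\varepsilon\, n^{1/k}/k^4$.*

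Together with [16], this shows that for every fixed $D\ge1$ the worst-case dimension is $n^{1/\lfloor (D+1)/2\rfloor}$, up to a factor $O(\log n)$. For instance, at $D=7$ the lower bound rises from $n^{1/5}$ to $n^{1/4}$.

**Theorem 2 (Lower bound for all norms).** *For the same graph and every $\varepsilon\in(0,1]$, each embedding into a $d$-dimensional normed space with distortion $k+1-\varepsilon$ has $d\ge c\,\varepsilon^2 n^{1/k}/k^4$.*

Call a metric *regular* if any two closed balls of the same radius have the same size. Vertex-transitive graphs are examples.

**Theorem 3 (Upper bounds for general norms).** *Fix an integer $k\ge2$ and $\varepsilon\in(0,1]$. An $n$-point metric embeds into some normed space of dimension $O_{k,\varepsilon}(n^{1/k}\log^3n)$*

1. *with distortion $k+\varepsilon$, if the metric is regular;*
2. *with distortion $2k-2+\varepsilon$, in general.*

The lower bound graphs are vertex-transitive for infinitely many $n$. The exponent for that class is therefore exactly $1/\lfloor D\rfloor$ at every non-integer $D>1$. For general metrics and $2<D<3$, the worst-case dimension is $\widetilde\Theta(\sqrt n)$, whereas $\ell_\infty$ needs $\Omega(n)$.

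**Theorem 4 (Two-hop structures).** *Let $k\ge1$ and $\alpha<2k+1$. For infinitely many $n$ there is an $n$-vertex graph on which every hub labeling and every two-hop spanner of stretch $\alpha$ has size $\Omega(n^{1+1/k}/k)$, and every tree cover of stretch $\alpha$ has size $\Omega(n^{1+1/k}/k^2)$. The bound $\Omega(n^{1+1/k}/k)$ also holds for $(\alpha,2)$-hopsets of weighted graphs.*

All four structures exist with stretch $2k-1$ and size $O(kn^{1+1/k})$ [23].

### 1.4 Preliminaries

**Hub labelings.** Each vertex $v$ receives a set $\mathrm{Hub}(v)\subseteq V$. The stretch is $\alpha$ if every pair $u\ne v$ has a common hub $w$ with $\mathrm{dist}(u,w)+\mathrm{dist}(w,v)\le\alpha\,\mathrm{dist}(u,v)$. The size is $\sum_v|\mathrm{Hub}(v)|$.

**Two-hop spanners and hopsets.** Let $H$ be a set of vertex pairs, each weighted by its distance in $G$. It is a two-hop spanner of stretch $\alpha$ if all $u,v$ are joined in $H$ by a path with at most two edges and length at most $\alpha\,\mathrm{dist}(u,v)$. It is an $(\alpha,2)$-hopset if such paths exist in $G\cup H$. The size is $|H|$.

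**Tree covers.** A tree cover is a family of trees on subsets of $V$, with edges weighted by distances in $G$. The stretch is $\alpha$ if every pair $u\ne v$ has distance at most $\alpha\,\mathrm{dist}(u,v)$ in some tree. The size is the total number of vertices in the trees.

We use three published results. Write $e_p(x)=e^{2\pi ix/p}$.

**Fact 1 (Weil; [15, Thm. 5.38]).** *If $p$ is prime and $q\in\mathbb F_p[y]$ has degree $m$ with $1\le m<p$, then $|\sum_{y\in\mathbb F_p}e_p(q(y))|\le(m-1)\sqrt p$.*

**Fact 2 ([10], inner product form).** *For any $m\ge2$ Euclidean unit vectors and any $\eta\in(0,1/2]$, some linear map into $\mathbb R^d$, with $d=O(\eta^{-2}\log m)$, preserves all their inner products up to an additive $\eta$.*

**Fact 3 ([22]).** *For every $n$-point metric and every $1\le s\le n$, there is a nonempty set $A$ of $O(s\log n)$ points such that every point $x$ satisfies $|\{u:\mathrm{dist}(u,x)<\mathrm{dist}(u,A)\}|\le4n/s$.*

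### 1.5 Notation

We write $t_+=\max(t,0)$. The closed and open balls of radius $r$ around $x$ are $B[x,r]$ and $B(x,r)$. A real function $f$ is *Lipschitz* if $|f(x)-f(y)|\le\mathrm{dist}(x,y)$ for all $x,y$; the constant is always $1$. Its *gap* on a pair $u,v$ is $|f(u)-f(v)|$. All normed spaces are real.

*Organization.* Section 2 constructs the graph and proves Theorem 1. Section 3 proves Theorems 2 and 3, and Section 4 proves Theorem 4.

## 2 Embeddings into $\ell_\infty$

**The construction.** Fix $k\ge1$ and a prime $p\ge(3k)^4$. Let $\mathcal A$ be the additive group $\mathbb F_p^k\times\mathbb Z_2$. For $x\in\mathbb F_p^*$ put
$$g(x)=(x,x^2,\dots,x^k,b(x))\in\mathcal A,$$
where $b(x)=0$ if $x$ is a square and $b(x)=1$ otherwise.

The graph $G=G_{k,p}$ is bipartite, and its sides $L$ and $R$ are copies of $\mathcal A$. For each $x\in\mathbb F_p^*$, an edge with *label* $x$ joins $a\in L$ to $a+g(x)\in R$. Thus $G$ has $4p^k$ vertices and degree $p-1$. It is vertex-transitive, since translations are automorphisms, and so is the map that negates each vertex and exchanges the sides.

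The *antipode* of $v$ is the vertex $\bar v=v+(0,\dots,0,1)$ on the same side.

**Analysis.** We first show that antipodes are far apart.

**Lemma 1.** *Two multisets of $j\le k$ elements of $\mathbb F_p$ with the same power sums of exponents $1,\dots,k$ are equal.*

**Proof.** Since $p>k$, Newton's identities determine the elementary symmetric functions from these power sums. The two multisets are therefore the roots of the same monic polynomial. ∎

**Lemma 2.** *Every vertex $v$ satisfies $\mathrm{dist}(v,\bar v)\ge2k+2$.*

**Proof.** A path from $v$ to $\bar v$ has even length $2j$. Let $x_1,\dots,x_j$ be the labels of its steps from $L$ to $R$, and let $y_1,\dots,y_j$ be the other labels. Then
$$\sum_i g(x_i)-\sum_i g(y_i)=(0,\dots,0,1).$$
If $j\le k$, Lemma 1 shows that the two multisets of labels coincide. The left side is then zero, a contradiction. ∎

We turn to expansion. For a function $f$ on $R$ and a vertex $u\in L$, let $Pf(u)$ be the average of $f$ over the neighbors of $u$. On each side, $\|\cdot\|_2$ refers to the uniform probability measure. Set
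$$\lambda=3k/\sqrt p,\qquad\text{so that}\qquad\lambda\le p^{-1/4}\le1/3.$$

**Lemma 3.**

1. *If $f$ has mean zero on $R$, then $\|Pf\|_2\le\lambda\|f\|_2$.*
2. *If $X\subseteq L$ and $Y\subseteq R$ have densities $\mu$ and $\nu$, then a uniformly random edge $(u,v)\in L\times R$ satisfies $|\Pr[u\in X,\ v\in Y]-\mu\nu|\le\lambda\sqrt{\mu\nu}$.*
3. *$G$ is connected and has diameter at most $6k$.*

**Proof.** The characters $\chi$ of $\mathcal A$ form an orthonormal eigenbasis of $P$, with eigenvalues
$$\frac1{p-1}\sum_{x\ne0}\chi(g(x))=\frac1{p-1}\sum_{x\ne0}(-1)^{\sigma b(x)}e_p(q(x)).$$
Here $\sigma\in\{0,1\}$, and $q$ is a polynomial of degree at most $k$ without constant term.

If $q=0$ and $\sigma=1$, the eigenvalue is zero. Suppose $q\ne0$. The squares and the non-squares each have the form $\{\rho y^2:y\ne0\}$ for some $\rho\neq0$. By Fact 1, the sum of $e_p(q(x))$ over either class has absolute value
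$$\frac12\Big|\sum_{y\ne0}e_p(q(\rho y^2))\Big|\le\frac{(2k-1)\sqrt p+1}{2}\le k\sqrt p.$$
So every nontrivial eigenvalue has absolute value at most $2k\sqrt p/(p-1)\le\lambda$. This proves (1).

In (2), the difference equals $\langle\mathbf 1_X,P(\mathbf 1_Y-\nu)\rangle$. Apply (1) and the Cauchy–Schwarz inequality.

For (3), expand the distribution of an $\ell$-step random walk in characters. Each vertex on the appropriate side is reached with probability at least $1/(2p^k)-\lambda^\ell$. This is positive for $\ell\ge4k+1$, so the diameter is at most $4k+2\le6k$. ∎

For an edge $(u,v)$, Lemma 2 gives $\mathrm{dist}(u,\bar v)\ge2k+1$. The key point is that a single Lipschitz function can hardly tell these distant pairs from edges.

**Lemma 4.** *For every Lipschitz function $f$ on $G$ and a uniformly random edge $(u,v)\in L\times R$,*
$$\mathbb E\,\big(|f(u)-f(\bar v)|-1\big)_+\le24k\lambda^2.$$

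**Proof.** For real $t$, let
$$X_t=\{x\in L:f(x)>t+1\},\qquad Y_t=\{y\in R:f(y)\le t\},$$
and let $\mu_t,\nu_t$ be their densities. Since $f$ is Lipschitz, no edge joins $X_t$ to $Y_t$. Lemma 3(2) therefore gives $\sqrt{\mu_t\nu_t}\le\lambda$.

The antipodes of $Y_t$ also form a set of density $\nu_t$. Applying Lemma 3(2) to that set,
$$\Pr[u\in X_t,\ \bar v\in Y_t]\le\mu_t\nu_t+\lambda\sqrt{\mu_t\nu_t}\le2\lambda^2.$$
This probability vanishes unless $\min f\le t\le\max f$, an interval of length at most $6k$. Hence
$$\mathbb E\,\big(f(u)-f(\bar v)-1\big)_+=\int\Pr[u\in X_t,\ \bar v\in Y_t]\,dt\le12k\lambda^2.$$
Adding the same bound for $-f$ proves the lemma. ∎

**Proof of Theorem 1.** Let $f_1,\dots,f_d$ be the coordinates of an embedding of $G$ with distortion $2k+1-\varepsilon$. Each is Lipschitz. For every edge $(u,v)$,
$$\sum_{i=1}^d\big(|f_i(u)-f_i(\bar v)|-1\big)_+\ge\frac{2k+1}{2k+1-\varepsilon}-1\ge\frac{\varepsilon}{3k}.$$
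Averaging over the edges and using Lemma 4, we get $24k\lambda^2d\ge\varepsilon/(3k)$. That is,
$$d\ge\frac{\varepsilon p}{648k^4}.$$

It remains to treat arbitrary $n$. If $n^{1/k}<8(3k)^4$, the claim follows from $d\ge1$ for any connected graph, provided $c$ is small enough. Otherwise, Bertrand's postulate gives a prime $p$ with $n^{1/k}/8\le p\le(n/4)^{1/k}$. Attach $n-4p^k$ leaves to one vertex of $G_{k,p}$. This does not change the distances inside $G_{k,p}$. ∎

## 3 Embeddings into general normed spaces

### 3.1 Lower bound for all norms

A general norm may use a different functional for each pair, so Lemma 4 no longer suffices. We use instead that all the functionals lie in one $d$-dimensional space.

**Proof of Theorem 2.** Let $\varphi$ embed $G_{k,p}$ into a $d$-dimensional space $Z$ with distortion $D=k+1-\varepsilon$. For a functional $\ell\in Z^*$, let $f_\ell$ be $\ell\circ\varphi$ minus its mean over $R$. The restrictions of the functions $f_\ell$ to $R$ form a space of mean-zero functions. Choose an orthonormal basis $\psi_1,\dots,\psi_m$ of it, where $m\le d$, and put
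$$Q(u)=\sum_{i=1}^m(P\psi_i(u))^2\qquad(u\in L).$$
By Lemma 3(1), the mean of $Q$ is at most $d\lambda^2$. Fix $u\in L$ with $Q(u)+Q(\bar u)\le2d\lambda^2$.

Choose $\ell$ of norm one with $\ell(\varphi(u)-\varphi(\bar u))=\|\varphi(u)-\varphi(\bar u)\|$. Then $f=f_\ell$ is Lipschitz. Let $f_R$ be its restriction to $R$. For a random edge $(x,y)\in L\times R$,
$$1\ge\mathbb E\,(f(y)-f(x))^2\ge\mathbb E\,\mathrm{Var}(f(y)\mid x)=\|f_R\|_2^2-\|Pf_R\|_2^2\ge(1-\lambda^2)\|f_R\|_2^2.$$
In particular $\|f_R\|_2\le2$. Expanding $f_R$ in the basis and applying Cauchy–Schwarz,
$$|Pf_R(u)|+|Pf_R(\bar u)|\le2\big(\sqrt{Q(u)}+\sqrt{Q(\bar u)}\big)\le4\lambda\sqrt d.$$
Every $x\in L$ satisfies $|f(x)-Pf_R(x)|\le1$. Together with Lemma 2, this gives
$$\frac{2k+2}{D}\le f(u)-f(\bar u)\le2+4\lambda\sqrt d.$$
Thus $2\lambda\sqrt d\ge(k+1)/D-1\ge\varepsilon/(2k)$, and $d\ge\varepsilon^2p/(144k^4)$. Arbitrary $n$ is handled as in Theorem 1. ∎

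### 3.2 Upper bound for regular metrics

The last proof leaves room for a gap of $2$: a functional can rise by one unit at $u$ and fall by one unit at $\bar u$. Our embeddings use exactly this freedom. They separate a pair by a positive bump at one point and a negative bump at the other.

**Lemma 5.** *Let $g,g'$ be nonnegative Lipschitz functions with $g(x)\le(s-\mathrm{dist}(x,u))_+$ and $g'(x)\le(s'-\mathrm{dist}(x,v))_+$ for all $x$. Suppose $s,s'\ge0$ and $s+s'\le\mathrm{dist}(u,v)$. Then $g-g'$ is Lipschitz, and its gap on $u,v$ is $g(u)+g'(v)$.*

**Proof.** By the triangle inequality the supports are disjoint, and $g(v)=g'(u)=0$. The Lipschitz condition needs checking only when $g(x)>0$ and $g'(y)>0$. In that case
$$g(x)+g'(y)\le s+s'-\mathrm{dist}(x,u)-\mathrm{dist}(y,v)\le\mathrm{dist}(x,y).\qquad∎$$

The next lemma turns such functions into a norm of low dimension. It adapts the standard passage from a bounded factorization to small approximate rank (see [14]).

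**Lemma 6.** *Let $\beta$ map an $n$-point metric into a Euclidean space, with $\|\beta(x)-\beta(y)\|^2\le K\,\mathrm{dist}(x,y)^2$ for all $x,y$. Let $D\geq1$. Suppose that for every pair $u\ne v$ there is a vector $a_{uv}$, with $\|a_{uv}\|^2\le M$, such that $f_{uv}=\langle a_{uv},\beta(\cdot)\rangle$ is Lipschitz and has gap at least $\mathrm{dist}(u,v)/D$ on $u,v$. Then, for $\varepsilon\in(0,1]$, the metric embeds with distortion $D+\varepsilon$ into a normed space of dimension $O(KMD^4\varepsilon^{-2}\log n)$.*

**Proof.** Put $\delta=\varepsilon/(4D^2)$ and $\eta=\delta/\sqrt{KM}$. The gap condition implies $\sqrt{KM}\ge1/D$, so $\eta\le1/4$. Apply Fact 2 to the normalized vectors $a_{uv}$ and $\beta(x)-\beta(y)$. It gives a linear map $\Pi$, into the required dimension, such that for all $u,v,x,y$,
$$\big|\langle\Pi a_{uv},\Pi\beta(x)-\Pi\beta(y)\rangle-(f_{uv}(x)-f_{uv}(y))\big|\le\delta\,\mathrm{dist}(x,y).$$
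Define $\|z\|_*=\max_{u\ne v}|\langle\Pi a_{uv},z\rangle|$, and pass to the quotient by the kernel of this seminorm. Then
$$(1/D-\delta)\,\mathrm{dist}(x,y)\le\|\Pi\beta(x)-\Pi\beta(y)\|_*\le(1+\delta)\,\mathrm{dist}(x,y).$$
After rescaling, the distortion is at most $D(1+\delta)/(1-\delta D)\le D+\varepsilon$. ∎

**The construction.** Consider a regular metric and let $\Delta=n^{1/k}$. For $0\le i\le k-1$, let $r_i$ be the least radius at which closed balls contain at least $\Delta^i$ points. Thus $r_0=0$. Put $r_k=\infty$ and $w_i=r_{i+1}-r_i$.

Call an integer $s$ a *scale* if some distance lies in $[2^s,2^{s+1})$. With $\theta=\varepsilon/(8k^2)$, define the set of *heights*
$$\mathcal H=\{j\theta2^s:\ s\text{ is a scale},\ j\in\mathbb Z,\ 0\le j\le2/\theta\}.$$
The map $\beta$ has one coordinate for each level $0\le i\le k-1$, each height $h\in\mathcal H$ with $h\le w_i$, and each point $z$:
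$$\beta_{i,h,z}(x)=\Delta^{-(i+1)/2}\,\big(r_i+h-\mathrm{dist}(x,z)\big)_+.$$

**Analysis.** We bound $K$, and then choose two levels for each pair.

**Lemma 7.** *The map $\beta$ satisfies the first condition of Lemma 6 with $K=O_{k,\varepsilon}(\log n)$.*

**Proof.** If $s$ is a scale, then some ball of radius $2^{s+2}$ contains two disjoint balls of radius $2^{s-2}$. By regularity, the ball size at least doubles between these radii. Hence there are at most $4\log_2n$ scales, and $|\mathcal H|=O(\theta^{-1}\log n)$.

Fix $i$ and $h$. The value $\beta_{i,h,z}(x)$ is nonzero only for $z\in B(x,r_{i+1})$, and this open ball has at most $\Delta^{i+1}$ points. These coordinates therefore contribute at most $2\,\mathrm{dist}(x,y)^2$ to $\|\beta(x)-\beta(y)\|^2$. So we may take $K=2k|\mathcal H|$. ∎

**Lemma 8.** *For every $\tau>0$ there are levels $i,j$ with $r_i+r_j\le(k-1)\tau/2$ and $w_i+w_j\ge\tau$.*

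**Proof.** Define $w(r)=w_i$ for $r\in[r_i,r_{i+1})$, and let $T=(k-1)\tau/2$. Each of the first $k-1$ intervals contributes at most $1$ to the integral of $1/w$, and the last contributes $0$. Therefore
$$\int_0^T\Big(\frac1{w(r)}+\frac1{w(T-r)}\Big)\,dr\le2(k-1).$$
At some $r\in[0,T]$ the integrand is at most $2(k-1)/T=4/\tau$. The inequality between the arithmetic and harmonic means gives $w(r)+w(T-r)\ge\tau$; this is immediate if either term is infinite. Take the levels whose intervals contain $r$ and $T-r$. ∎

**Proof of Theorem 3(1).** Fix $u\ne v$, and take $i,j$ from Lemma 8 with $\tau=\mathrm{dist}(u,v)/k$. Write $\tau$ as a sum of two nonnegative numbers, bounded by $w_i$ and $w_j$ respectively. Round both down to multiples of $\theta2^s$, where $s$ is the scale of $\mathrm{dist}(u,v)$. This gives heights $h\le w_i$ and $h'\le w_j$ with
$$\tau\ge h+h'\ge(1/k-2\theta)\,\mathrm{dist}(u,v)\ge\frac{\mathrm{dist}(u,v)}{k+\varepsilon/2}.$$

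Define
$$g(x)=\frac1{|B[u,r_i]|}\sum_{z\in B[u,r_i]}\big(r_i+h-\mathrm{dist}(x,z)\big)_+.$$
This is an average of Lipschitz functions, so it is Lipschitz. It satisfies $g(u)\ge h$ and $g(x)\le(2r_i+h-\mathrm{dist}(x,u))_+$. Moreover $g=\langle a,\beta(\cdot)\rangle$ for a vector $a$ with
$$\|a\|^2=\Delta^{i+1}/|B[u,r_i]|\le\Delta.$$

Define $g'$ in the same way from $v$, $j$ and $h'$. Since
$$(2r_i+h)+(2r_j+h')\le(k-1)\tau+\tau=\mathrm{dist}(u,v),$$
Lemma 5 shows that $g-g'$ is Lipschitz and has gap at least $h+h'$. Its coefficient vector has squared norm at most $4\Delta$. Apply Lemma 6 with $D=k+\varepsilon/2$, $M=4\Delta$ and error $\varepsilon/2$. The dimension is $O_{k,\varepsilon}(n^{1/k}\log^2n)$. ∎

### 3.3 Upper bound for general metrics

Without regularity we can still use two-sided functions at the first and last levels. In between we use the random sets of Matoušek [16]. The division into nearby points and landmarks also underlies the stretch-2 oracles of [20].

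**The construction.** Let $\Delta=n^{1/k}$, and take $A$ from Fact 3 with $s=n/\Delta$. Put $\Gamma=|A|^{1/(k-1)}=O(\Delta\log n)$. For $0\le i\le k-2$, let $\rho_i(x)$ be the least $r$ with $|B[x,r]\cap A|\ge\Gamma^i$. In particular $\rho_0(x)=\mathrm{dist}(x,A)$.

The coordinates of $\beta$ are the following Lipschitz functions.

- **(C1)** The cone $c_u(x)=(\rho_0(u)-\mathrm{dist}(x,u))_+$, for every point $u$.
- **(C2)** The functions $\rho_0,\dots,\rho_{k-2}$.
- **(C3)** For each $0\le i\le k-3$, the functions $\mathrm{dist}(\cdot,S)$ for $O(\Gamma\log n)$ independent random sets $S\subseteq A$. Each set contains each point of $A$ independently with probability $1/(2\Gamma^{i+1})$. Empty sets are discarded.
- **(C4)** The functions $\mathrm{dist}(\cdot,z)$ for $z\in N$, where $N$ is a set of $O(\Gamma\log n)$ points meeting every ball $B[u,\rho_{k-2}(u)]$.

**Analysis.** Each ball in (C4) contains at least a $1/\Gamma$ fraction of $A$, so a random sample of $A$ provides $N$.

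For a pair $u\neq v$ write $\tau=\mathrm{dist}(u,v)/(2k-2)$. Call the ordered pair $(u,v)$ *$i$-separated* if
$$\rho_{i+1}(v)\ge\rho_i(u)+\tau\qquad\text{and}\qquad2\rho_i(u)+\tau\le\mathrm{dist}(u,v).$$
For such a pair, the balls $B[u,\rho_i(u)]$ and $B(v,\rho_i(u)+\tau)$ are disjoint. The first contains at least $\Gamma^i$ points of $A$, and the second fewer than $\Gamma^{i+1}$. A random set of level $i$ meets the first and misses the second with probability at least
$$(1-e^{-1/(2\Gamma)})\cdot\tfrac12\ge1/(8\Gamma).$$
When this happens, its coordinate has gap at least $\tau$. By a union bound at each level, we can fix the sets so that every $i$-separated pair has such a coordinate.

**Lemma 9.** *For every pair $u\ne v$, some Lipschitz function $\langle a,\beta(\cdot)\rangle$ with $\|a\|^2\le2$ has gap at least $\tau$ on $u,v$.*

**Proof.** Suppose not. We show by induction that
$$\rho_i(u)+\rho_i(v)<(2i+1)\tau\qquad(0\le i\le k-2).\tag{1}$$

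The cone $c_u$ has gap $\min(\rho_0(u),\mathrm{dist}(u,v))$, so $\rho_0(u)<\tau$. Likewise $\rho_0(v)<\tau$. Since $2\tau\le\mathrm{dist}(u,v)$, Lemma 5 shows that $c_u-c_v$ is Lipschitz, with gap $\rho_0(u)+\rho_0(v)$. This proves (1) for $i=0$.

Assume (1) for some $i\le k-3$. By (C2) we have $|\rho_i(u)-\rho_i(v)|<\tau$, so $\rho_i(u)<(i+1)\tau$. Hence
$$2\rho_i(u)+\tau<(2k-3)\tau<\mathrm{dist}(u,v).$$
By (C3) the pair is not $i$-separated, so $\rho_{i+1}(v)<\rho_i(u)+\tau$. Symmetrically, $\rho_{i+1}(u)<\rho_i(v)+\tau$. Adding these proves (1) for $i+1$.

Now choose $z,z'\in N$ within distances $\rho_{k-2}(u)$ of $u$ and $\rho_{k-2}(v)$ of $v$, respectively. The function $f=\frac12(\mathrm{dist}(\cdot,z')-\mathrm{dist}(\cdot,z))$ is Lipschitz. By the triangle inequality and (1),
$$f(u)-f(v)\ge\mathrm{dist}(u,v)-\rho_{k-2}(u)-\rho_{k-2}(v)>\tau,$$
a contradiction. ∎

**Proof of Theorem 3(2).** By Fact 3, at most $4\Delta$ cones are nonzero at any point. There are $O(k\Gamma\log n)$ other coordinates. Hence Lemma 6 applies with
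$$K=8\Delta+O(k\Gamma\log n)=O(k\Delta\log^2n),\qquad M=2,\qquad D=2k-2.\qquad∎$$

## 4 Two-hop spanners, hopsets and tree covers

We return to $G=G_{k,p}=(V,E)$. In a graph of girth greater than $2k$, shortest paths of length at most $k$ are unique. In $G$ they are unique up to the order of their labels, and this suffices.

**Lemma 10.** *If $1\le\mathrm{dist}(w,v)\le k$, then at most $k$ neighbors of $v$ are closer to $w$ than $v$ is.*

**Proof.** Take a shortest path from $w$ to $v$. Let $X$ be the multiset of labels of its steps from $L$ to $R$, and let $Y$ be the multiset of the other labels. The endpoint depends only on these multisets. They are disjoint, since cancelling a common label would give a shorter walk.

Let $X',Y'$ come from another shortest path. The multiset unions $X+Y'$ and $X'+Y$ have size $\mathrm{dist}(w,v)\le k$ and the same first $k$ power sums. By Lemma 1 they are equal. Since $X$ and $Y$ are disjoint and $|X|=|X'|$, it follows that $X=X'$ and $Y=Y'$. So there are at most $k$ choices for the last label, and that label determines the neighbor of $v$. ∎

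**Lemma 11.** *Suppose the endpoints of every edge $(u,v)$ have a common hub $w$ with $\mathrm{dist}(u,w)+\mathrm{dist}(w,v)<2k+1$. Then $\sum_v|\mathrm{Hub}(v)|\ge|E|/k$.*

**Proof.** As $G$ is bipartite, the two distances are $j-1$ and $j$ for some $j$, and $j\le k$. Charge the edge to the occurrence of $w$ in the hub set of the farther endpoint. By Lemma 10, each occurrence is charged at most $k$ times. ∎

**Proof of Theorem 4.** Here $|E|=|V|(p-1)/2=\Omega(|V|^{1+1/k})$, and $p$ can be arbitrarily large. Lemma 11 settles hub labelings. We reduce the other three structures to it.

For a two-hop spanner $H$, let $\mathrm{Hub}(v)$ consist of $v$ and its neighbors in $H$. Then $|V|+2|H|\ge|E|/k$.

For a tree cover, root every tree. Let $\mathrm{Hub}(v)$ contain $v$ and its $2k$ nearest ancestors (or all, if there are fewer) from each tree containing $v$. The endpoints of an edge of $G$ are joined in some tree by a path of length below $2k+1$. This path has at most $2k$ edges, so its highest vertex is a suitable common hub. The size of the cover is therefore at least $|E|/(k(2k+1))$.

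For hopsets, attach to each $v\in V$ a leaf $v'$ by an edge of weight $\delta>0$, where $\alpha(1+2\delta)<2k+1$. Let $\pi$ send both $v$ and $v'$ to $v$. This map does not increase distances. Given an $(\alpha,2)$-hopset $H$, put
$$\mathrm{Hub}(v)=\{v\}\cup\{\pi(x):(v',x)\in H\}.$$
For each edge $(u,v)$ of $G$, there is a path from $u'$ to $v'$ with at most two edges and length below $2k+1$. Let $x$ be its middle vertex, or $x=v'$ if it has one edge. Then $\pi(x)$ is a common hub of $u$ and $v$ as required by Lemma 11. Again $|V|+2|H|\ge|E|/k$, and the weighted graph has $2|V|$ vertices. ∎

## 5 Conclusion

We asked which consequences of the girth conjecture can be proved without it. For embeddings into $\ell_\infty$ and for the two-hop structures of Thorup and Zwick, the exponent $1/k$ is optimal for every $k$, whether or not the conjecture holds. When the norm may depend on the metric, distortion close to $k$ replaces $2k-1$ on regular metrics, much as it does for non-adjacent pairs in hybrid spanners.

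Two questions remain. First, our graphs have short cycles, so they give no new bound for the girth problem, for ordinary or hybrid spanners, or for unrestricted distance oracles. Second, for general metrics and $D\ge3$, Theorems 2 and 3(2) do not match. It would be interesting to decide whether distortion $k+\varepsilon$ in dimension $n^{1/k+o(1)}$ is attainable for every metric.
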